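\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,natbib}\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\V}{\mathcal V}
\newcommand{\M}{\mathcal M}

\begin{document}

\title{Drawing the Line: Recovering Many Hidden Thresholds\\ in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study outcomes that depend on $d$ Gaussian covariates only through which of $k$ unknown, possibly noisy, linear thresholds are crossed. Intersections of halfspaces, max-affine regression, regression under self-selection and threshold networks can all be put in this form. The known general algorithms for these models take more than polynomial time, even when the thresholds have well conditioned normals. We propose ``Annihilator Score Matching'' (ASM), which combines Tweedie's formula with integration by parts to search for differential operators that annihilate the regression function. ASM recovers every threshold with a non-negligible effect on the mean outcome, in time polynomial in $d$, $k$, the condition number and the inverse accuracy. The rule that combines the thresholds is arbitrary and unknown, as is the covariance of the noise. We obtain polynomial time algorithms for the non-degenerate case of all four models. In particular, intersections of up to $d$ halfspaces are properly learnable in smoothed polynomial time.
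\end{abstract}

\section{Introduction}

Many outcomes are settled by several linear scores at once, while the analyst sees only the verdict. A loan is approved if the applicant passes every one of a lender's internal checks. A worker takes the best paid of several jobs, and a survey records the wage but not the job \citep{roy}. A threshold network reports a label but not the states of its hidden units. In each case we would like to recover $k$ hidden linear rules from $d$ covariates and the outcome. These rules have only $k(d+1)$ parameters, and the main difficulty is computational.

Consider the lender, and suppose that she applies $k=100$ checks, with linearly independent weights, to Gaussian covariates. Had she reported the {\it number} of checks passed, the problem would be routine. The third Hermite moment of that count is a sum of $k$ rank one tensors, and tensor decomposition is the standard tool for such additive models \citep{jsa,atv}. Instead she reports only whether all the checks were passed. Now every pair and triple of checks also contributes, and the low rank structure is lost. Second moments still reveal the span of the weights, but this leaves a space of dimension $100$ to search. Does linear independence, which makes additive outcomes tractable, also give polynomial time when the outcome is a non-linear function of the hidden units? To our knowledge this question has been open even for the lender's conjunction.

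Her problem is that of learning an intersection of halfspaces, which goes back to \citet{baum} and \citet{bk}. For Gaussian inputs and error $\epsilon$, \citet{kos} need time $d^{O(\log k/\epsilon^2)}$. \citet{vempala} needs a polynomial times $\min\{k^{\tilde O(\log k/\epsilon^4)},(k/\epsilon)^{O(k)}\}$. Recent work gives subexponential algorithms for more general inputs \citep{aps,pv}, a $d^{O(\log (k/\epsilon))}$ dependence on the dimension in a model with only positive and unlabeled data \citep{dikm}, and noise tolerant learners for multi-index models \citep{dikz,dkm}. None of these is polynomial in both $k$ and $1/\epsilon$ for intersections. The worker's problem has a similar history. The max-affine regression method of \citet{gpgr} is initialized by a search that is exponential in $k$. For regression under self-selection, the bounds of \citet{cdiz} and \citet{gm} were improved by \citet{kmz} to $\mathrm{poly}(d,k,1/\epsilon)+k^{O(k)}$.

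The polynomial time results closest to ours rely on an exact or approximate reduction to an additive problem. If the normals are orthogonal, the positive examples have independent components, and one can use methods like those of \citet{fjk}. \citet{gp} recover the lowest layer of a deep network when the thresholds are so high that units rarely fire together. In the other direction, \citet{dsv} show, under a cryptographic assumption, that non-degenerate weights do not make depth three ReLU networks learnable.

Our approach comes from the ECAP method of \citet{jrr} for correcting selection bias in probability estimates. ECAP has two steps. First, Tweedie's formula \citep{efron} replaces an unobserved quantity by a derivative of an observable one. Second, a weighted score function is fitted directly, by minimizing a quadratic risk that integration by parts turns into a sample average. The boundary terms disappear because the weight, $\tilde p(1-\tilde p)$, vanishes on the boundary. In that problem the boundary is known and the score is not. We exchange their roles: the score is known, and we search for the weights that make the boundary terms disappear.

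For example, if $x\sim N(0,1)$ and $y=f(x)=1\{x>\theta\}$, then $(x-\theta)f'=0$. Integrating by parts gives $E[y\{x(x-\theta)-1\}]=0$, which determines $\theta$. If noise of variance $\sigma^2$ is added before thresholding, Tweedie's formula changes the equation to $(x-\theta)f'+\sigma^2f''=0$. We show that each of $k$ independent thresholds satisfies an equation of this kind, however the thresholds are combined, and that all $k$ equations can be found by linear algebra.

Several other ideas should be credited. Fitting scores through integration by parts, with or without boundary weights, is developed in \citet{hyv05,hyv07}. \citet{lp} and \citet{bjl} use Stokes' formula to recover a polynomial that vanishes on the boundary of a set. For $k$ halfspaces that polynomial has degree $k$, whereas our operators have degree two for every $k$. Differential equations for Gaussian orthant probabilities appear in \citet{kt}. \citet{kayal} recovers a hidden change of variables from the Lie algebra of symmetries of a polynomial, and our last step is a regularized form of Jennrich's simultaneous diagonalization \citep{harshman}.

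We contribute three things. The first is an identity showing that moments of bounded degree determine every threshold that affects the mean outcome, whatever $k$ may be. The second is the ASM estimator, which turns this identity into a polynomial time algorithm with a $\sqrt n$ rate. The third is a positive answer to the question above for intersections of halfspaces, max-affine regression and self-selection, and for two layer threshold networks in which each unit affects the mean. All of our results require linearly independent normals. We do not resolve the worst case problem with dependent normals.

Section~\ref{method.sec} sets out the model and the risk, derives an oracle, and then defines and analyzes ASM. Section~\ref{ext.sec} extends the method to other covariate distributions and to thresholds with no first order effect. Section~\ref{app.sec} treats the applications and Section~\ref{disc.sec} lists some remaining questions. The proofs are collected in the appendix.

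\section{Methodology}
\label{method.sec}

We observe $n$ independent copies of $(x,y)$, where $x\sim N(0,I_d)$, $d\ge2$ and $|y|\le1$. We write $p$ for the density of $x$ and put $f(x)=E(y|x)$.

\subsection{Modeling $y$ and Selecting a Risk Function}

Let $\ell_j(x)=a_j^Tx-\theta_j$, with $|a_j|=1$, for $j=1,\ldots,k$. We call these affine functions the {\it units}. Our model is
\begin{equation}
\label{model}
E(y|x,\eta)=F\big(1\{\ell_1(x)+\eta_1>0\},\ldots,1\{\ell_k(x)+\eta_k>0\}\big),
\end{equation}
where $F:\{0,1\}^k\to[-1,1]$ is arbitrary and $\eta\sim N(0,\Gamma)$ is unobserved and independent of $x$. The matrix $\Gamma$ may be singular or zero. None of $k$, $F$ and $\Gamma$ is known. For $\kappa\ge2$, we call the model {\it $\kappa$-regular} if, for every $j$,
\begin{equation}
\label{regular}
\mathrm{dist}\big(a_j,\mathrm{span}\{a_i:i\ne j\}\big)\ge1/\kappa,\qquad |\theta_j|\le\kappa,\qquad \|\Gamma\|_{op}\le\kappa.
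\end{equation}
This forces $k\le d$. Since $F$ may ignore a unit, we also need to measure how much each one matters. We use the {\it sensitivity}
$$w_j=-\frac{\partial E(y)}{\partial\theta_j}.$$

Next we define a risk. A {\it monomial} is an operator $M=x^\mu\partial^\nu$, which differentiates and then multiplies. Its degree is $|\mu|+|\nu|$, and $\M_r$ is the set of monomials of degree at most $r$. Every differential operator $A$ with polynomial coefficients is a unique linear combination of monomials, and $\|A\|$ denotes the Euclidean norm of its coefficients. We use the same notation for affine functions. The bounded function $f$ is a tempered distribution and $p$ is a Schwartz function, so the linear functional
$$L(A)=\langle Af,p\rangle$$
is well defined. We search over the space
$$\V=\mathrm{span}\{\partial_a,\ x_b\partial_a,\ \partial_a\partial_b:\ 1\le a,b\le d\},$$
and measure how far $V\in\V$ is from annihilating $f$ by the quadratic form
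\begin{equation}
\label{risk}
R(V)=\sum_{M\in\M_{11}}L(MV)^2.
\end{equation}
Note that each $V\in\V$ maps affine functions to affine functions, and maps constants to zero.

\subsection{The Oracle Estimator}
\label{oracle.sec}

Let $a_{k+1},\ldots,a_d$ be an orthonormal basis for the orthogonal complement of $a_1,\ldots,a_k$. We treat these vectors as units that $F$ ignores, with $\theta_j=0$ and $w_j=0$, and we pad $\Gamma$ with zeros. Put $\ell_0=1$, so that $\ell_0,\ldots,\ell_d$ is a basis for the affine functions. Let $b_1,\ldots,b_d$ be the dual vectors, with $a_i^Tb_j=\delta_{ij}$, and define
\begin{equation}
\label{ops}
D_j=b_j^T\nabla,\qquad Z_j=\ell_j+\sum_{m=1}^d\Gamma_{jm}D_m,\qquad E_j=Z_jD_j.
\end{equation}
Moving in the direction $b_j$ changes only the $j$th unit, so the mean of $y$ after $\theta_j$ is raised by $h$ is $\int f(x-hb_j)p(x)dx$. Hence $w_j=L(D_j)$. The operator $Z_j$ is the Tweedie correction of $\ell_j$: it stands in for the unobserved quantity $\ell_j+\eta_j$. Our first result says that it is the right boundary weight.

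\begin{theorem}
\label{ann.thm}
Under \eqref{model}, with linearly independent $a_j$, we have $E_j\in\V$ and $E_jf=0$ for $j=1,\ldots,d$. In particular, $R(E_j)=0$.
\end{theorem}

The harder direction is the converse. The risk involves only moments of bounded degree, so one might expect it to have spurious zeros once $k$ is large. The next result rules these out. For $V\in\V$, define coefficients $v_{ji}$ by
\begin{equation}
\label{coef}
V\ell_j=\sum_{i=0}^dv_{ji}\ell_i,\qquad j=1,\ldots,d.
\end{equation}

\begin{theorem}
\label{id.thm}
Suppose that \eqref{model} is $\kappa$-regular. For each $1\le j\le d$ and $0\le i\le d$ with $i\ne j$, there is an operator $\Psi_{ji}$ of degree at most $11$, with $\|\Psi_{ji}\|\le(d\kappa)^C$, such that
\begin{equation}
\label{identity}
\Psi_{ji}Vf=v_{ji}D_jf\qquad\text{for all }V\in\V.
\end{equation}
Here $C$ is an absolute constant. Consequently,
\begin{equation}
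\label{id.bound}
|w_jv_{ji}|\le(d\kappa)^C\sqrt{R(V)}.
\end{equation}
\end{theorem}

Thus, every unit with $w_j\neq0$ is an eigenvector of every operator with zero risk. To locate these units we use the linear function
\begin{equation}
\label{seed}
g(x)=\sum_{a=1}^dL(\partial_a)x_a=\sum_{j=1}^dw_j\ell_j(x)+\text{constant}.
\end{equation}
The second equality holds because $\nabla=\sum_ja_jD_j$. If $R(V)=0$ then $Vg=\sum_jw_jv_{jj}\ell_j$, and in particular $E_jg=w_j\ell_j$. So an oracle that knows $L$ can compute
$$\{Vg:R(V)=0\}=\mathrm{span}\{\ell_j:w_j\ne0\}.$$
It can then draw a random operator $U$ with zero risk. On this span $U$ has distinct eigenvalues, and its eigenvectors are the units.

\subsection{Estimation}

To imitate the oracle we need estimates of $R$ and $g$, and a stable replacement for the eigenvector computation.

\subsubsection{Estimation of $R$ and $g$}

We never estimate $f$ or its derivatives. For $M=x^\mu\partial^\nu$, integration by parts gives
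\begin{equation}
\label{parts}
L(M)=E\,[y\,S_M(x)],\qquad\text{where}\quad S_M=(-1)^{|\nu|}\,\frac{\partial^\nu(x^\mu p)}{p}.
\end{equation}
The score function $S_M$ is a known polynomial. For each $M\in\M_{13}$ let $\hat L(M)$ be the sample average of $yS_M(x)$, and extend $\hat L$ linearly. Substituting $\hat L$ into \eqref{risk} and the first expression in \eqref{seed} gives $\hat R$ and $\hat g$.

\subsubsection{Estimation of the units}

Sensitivities can be arbitrarily small, so $\hat R$ need not have a spectral gap and we cannot rely on estimating its null space. We use a ridge penalty instead. Given tuning parameters $\lambda$ and $\gamma$, ASM proceeds as follows.
\begin{enumerate}
\item Draw $\zeta\in\V$ with independent $N(0,1)$ coefficients, and set
$$U=\arg\min_{V\in\V}\ \hat R(V)+\lambda^2\|V-\zeta\|^2.$$
\item For each $t\in\lambda\mathbb Z$ with $|t|\le\kappa\|U\|+1$, minimize
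$$Q_t(V)=\hat R(V)+\|(U-t)V\hat g\|^2+\lambda^2\|V\|^2$$
over $V\in\V$, subject to $\|V\hat g\|=1$. If the solution has $Q_t(V)\le\gamma^2$, record the affine function $V\hat g$, rescaled so that its gradient has length one.
\item Go through the recorded functions in turn. Keep a function unless its gradient is within $1/(2\kappa)$, up to sign, of the gradient of one already kept.
\end{enumerate}
Step 1 is a linear system. Step 2 is a symmetric generalized eigenvalue problem, for which any solution within a factor of two of the minimum will do. We measure time by the number of real arithmetic operations.

\subsection{Finite sample results}

We can now state the main result.

\begin{theorem}
\label{main.thm}
There are absolute constants $C_0$ and $C$ with the following property. Suppose that \eqref{model} is $\kappa$-regular, and let $0<w\le1$ and $0<\delta\le1/(8\kappa)$. Run ASM with
$$K=(d\kappa)^{C_0},\qquad\gamma=\delta/K,\qquad\lambda=w\gamma/K,\qquad n\ge\frac{(d\kappa)^C}{w^2\delta^2}.$$
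With probability at least $0.95$, it takes time polynomial in $n$, and there is a set $J$ with
$$\{j:|w_j|\ge w\}\subseteq J\subseteq\{1,\ldots,k\}$$
such that the output consists of one function $\hat\ell_j$ for each $j\in J$, where
$$\min\big\{\|\hat\ell_j-\ell_j\|,\ \|\hat\ell_j+\ell_j\|\big\}\le\delta.$$
\end{theorem}

\begin{remark}
The sign cannot be identified, because $F$ is arbitrary. Units with $|w_j|<w$ may be missed, but they do not interfere with the others, and ASM reports no false units.
\end{remark}

\begin{remark}
Some independence is needed at this level of generality. \citet{dkz} construct two layer threshold networks with $k$ parallel units for which statistical query algorithms have complexity $d^{\Omega(k)}$.
\end{remark}

\section{ASM Extensions}
\label{ext.sec}

The identity \eqref{identity} involves neither $p$ nor $w_j$. This allows us to relax the assumptions on both.

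\subsection{Non-Gaussian Covariates}

\begin{theorem}
\label{input.thm}
Let $x$ have a positive density $p$ in the Schwartz class. Suppose that, for all $M\in\M_{13}$, the function $S_M$ in \eqref{parts} can be evaluated and $ES_M(x)^2\le B$, where $B\ge1$. Then Theorem~\ref{main.thm} holds with $(d\kappa B)^{C_0}$ and $(d\kappa B)^C$ in place of $(d\kappa)^{C_0}$ and $(d\kappa)^C$.
\end{theorem}

For example, let $x=m+u$, where $u$ has the standard Gaussian density $\varphi$ and $m$ is independent of $u$, with any known distribution on a ball of radius $r$. Tweedie's formula takes the form $\partial^\nu p/p=E[\partial^\nu\varphi(u)/\varphi(u)\,|\,x]$, and Jensen's inequality shows that $B$ is bounded by a polynomial in $r$.

\subsection{Units with No First Order Effect}

We return to Gaussian covariates. A unit can matter even though $w_j=0$, as happens when $F$ is a parity. For an integer $s\ge0$, define
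$$w_j^{(s)}=\max_{M\in\M_s}|L(MD_j)|.$$
To find such units we replace $\M_{11}$ by $\M_{11+s}$ in \eqref{risk}. We then carry out Step 2 once for each $M\in\M_s$, using $\hat g_M(x)=\sum_a\hat L(M\partial_a)x_a$ in place of $\hat g$.

\begin{theorem}
\label{order.thm}
For this procedure, Theorem~\ref{main.thm} holds with $w_j^{(s)}$ in place of $|w_j|$, provided each factor $(d\kappa)^{C'}$ is replaced by $C_s(d\kappa)^{C'(s+1)}$ for a suitable constant $C_s$ depending only on $s$.
\end{theorem}

For the parity of the signs of $s+1$ coordinates, $w_j^{(s)}$ is a positive constant, and statistical query algorithms have complexity $d^{\Omega(s)}$ \citep{bfj}. For such algorithms, the exponent is therefore of the right order.

\section{Applications}
\label{app.sec}

Throughout this section $x\sim N(0,I_d)$.

\subsection{Intersections of Halfspaces}

For intersections, no assumption on the sensitivities or on the $\theta_j$ is needed.

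\begin{theorem}
\label{inter.thm}
Let $S=\{x:\ell_j(x)>0\text{ for }j=1,\ldots,k\}$, where each $a_j$ is at distance at least $1/\kappa$ from the span of the others. Given $\kappa$, $\epsilon\in(0,1)$ and examples labeled by $y=1\{x\in S\}$, one can find a set $\hat S$ with $P(x\in\hat S\triangle S)\le\epsilon$, with probability at least $0.9$, in time $\mathrm{poly}(d,\kappa,1/\epsilon)$. The set $\hat S$ is either empty or an intersection of at most $k$ halfspaces.
\end{theorem}

A small random perturbation of any instance satisfies the hypothesis.

\begin{corollary}
\label{smooth.cor}
Take any $k\le d$ halfspaces with unit normals, and add independent $N(0,\sigma^2I_d/d)$ vectors to the normals, where $0<\sigma\le1$. With probability at least $0.98$ over the perturbation, the algorithm of Theorem~\ref{inter.thm} learns the resulting intersection in time $\mathrm{poly}(d,1/\sigma,1/\epsilon)$.
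\end{corollary}

\subsection{Self-Selection and Max-Affine Regression}

Suppose that we observe $x$ and
\begin{equation}
\label{max.model}
Y=\max_{1\le j\le k}\big(\alpha_j+\beta_j^Tx+\eta_j\big),\qquad\eta\sim N(0,\Gamma),
\end{equation}
where $\eta$ is independent of $x$, but not the index that attains the maximum. Independent $\eta_j$ give the self-selection model of \citet{cdiz}. Identical $\eta_j$ give max-affine regression with Gaussian noise.

\begin{theorem}
\label{max.thm}
Suppose that $|\alpha_j|$, $|\beta_j|$ and $\|\Gamma\|_{op}$ are at most $B$, where $B\ge1$, and that each vector $(1,\beta_j)$ is at distance at least $1/B$ from the span of the others. Suppose also that each index attains the maximum with probability at least $\pi_0$. Given $B$, $\pi_0$ and $\epsilon\in(0,1)$, one can estimate all of the $(\alpha_j,\beta_j)$ to within $\epsilon$, up to relabeling, with probability at least $0.95$, in time $\mathrm{poly}(d,B,1/\pi_0,1/\epsilon)$.
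\end{theorem}

The earlier work on self-selection assumes a separation condition in place of independence, so neither setting contains the other. Where both apply, and $B$ and $1/\pi_0$ are polynomially bounded, the term $k^{O(k)}$ is replaced by a polynomial. We also allow the errors to have any unknown correlation.

\subsection{Threshold Networks}

Theorem~\ref{main.thm} already recovers the sensitive first layer units of a threshold network of any depth, since the upper layers can be absorbed into $F$. With two layers we can learn the whole network.

\begin{corollary}
\label{net.cor}
Let $y=1\{c_0+\sum_jc_j1\{\ell_j(x)>0\}>0\}$, for arbitrary real $c_j$. Suppose that \eqref{regular} holds and $|w_j|\ge w$ for all $j\le k$. With probability at least $0.9$, one can find a network of the same form and width, with classification error at most $\epsilon$, in time $\mathrm{poly}(d,\kappa,1/w,1/\epsilon)$.
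\end{corollary}

\section{Discussion}
\label{disc.sec}

Interactions between hidden units destroy the low rank structure on which tensor methods depend. They do not disturb the differential equation that each unit satisfies, and these equations can be estimated from sample averages. This is why ASM avoids a search that is exponential in $k$.

Several questions remain. The most important is whether intersections of halfspaces can be learned in polynomial time when the normals are dependent, and in particular when $k>d$. The dual vectors $b_j$ then do not exist, and our argument does not apply. Our guarantees are also purely theoretical. ASM uses moments of degree $13$, we have not tried to reduce the exponents, and we report no numerical experiments. Finally, it would be useful to handle ReLU units, and to combine Theorem~\ref{input.thm} with score functions estimated from unlabeled data.

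\appendix

\bigskip\noindent
In the proofs, $A\lesssim B$ means that $A\le(d\kappa)^{C}B$ for an absolute constant $C$ that does not depend on $C_0$. The elementary norm bounds that we use are gathered in Lemma~\ref{norm.lem} of Appendix~\ref{supp.sec}.

\section{Proof of Theorem~\ref{ann.thm}}

We have $E_j=\ell_jD_j+\sum_m\Gamma_{jm}D_mD_j$, which lies in $\V$. Use the coordinates $z_j=\ell_j(x)$, $1\le j\le d$, in which $D_j=\partial/\partial z_j$. Let
$$f_0(z)=F(1\{z_1>0\},\ldots,1\{z_k>0\}).$$
For each $j$ we can write $f_0=h_0+h_11\{z_j>0\}$, where $h_0$ and $h_1$ are bounded functions of the other coordinates. Hence $D_jf_0$ is the product of $h_1$ and a point mass at $z_j=0$, and so $z_jD_jf_0=0$.

Let $Tu(z)=Eu(z+\eta)$, so that $f=Tf_0$. The operator $T$ commutes with $D_j$. For a Schwartz function $u$, Gaussian integration by parts gives
$$T(z_ju)=E[(z_j+\eta_j)u(z+\eta)]=z_jTu+\sum_m\Gamma_{jm}D_mTu=Z_jTu,$$
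which is Tweedie's formula. On the Fourier side $T$ multiplies by $\exp(-\omega^T\Gamma\omega/2)$, a smooth function with bounded derivatives, even if $\Gamma$ is singular. So $T$ is continuous on tempered distributions, and the identity extends to them. Therefore $E_jf=Z_jTD_jf_0=T(z_jD_jf_0)=0$.

\section{Proof of Theorem~\ref{id.thm}}

Since $D_j\ell_i=\delta_{ij}$ and $\Gamma$ is symmetric, for $1\le i,j\le d$ we have
$$[D_j,Z_i]=\delta_{ij},\qquad[D_i,D_j]=0,\qquad[Z_i,Z_j]=\Gamma_{ij}-\Gamma_{ji}=0.$$
It follows that
\begin{equation}
\label{comm}
[E_m,Z_i]=\delta_{mi}Z_i,\qquad[E_m,D_j]=-\delta_{mj}D_j.
\end{equation}
Put $Z_0=1$. The space $\V$ is spanned by the operators $\ell_iD_j$ and $D_iD_j$, and $Z_iD_j-\ell_iD_j$ is a combination of operators of the second type. So every $V\in\V$ can be written as
$$V=\sum_{j=1}^d\sum_{i=0}^dv_{ji}Z_iD_j+\sum_{1\le i\le j\le d}q_{ij}D_iD_j.$$
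Applying both sides to $\ell_j$ shows that these $v_{ji}$ are the coefficients in \eqref{coef}. We set $q_{ji}=q_{ij}$.

By \eqref{comm} and Theorem~\ref{ann.thm}, each term of $Vf$ is a joint eigenvector of $E_1,\ldots,E_d$:
$$E_m(Z_iD_jf)=(\delta_{mi}-\delta_{mj})Z_iD_jf,\qquad E_m(D_iD_jf)=-(\delta_{mi}+\delta_{mj})D_iD_jf.$$
We can therefore isolate any one term by applying polynomials in the $E_m$.

Fix $j$. The eigenvalues of $E_j$ that occur lie in $\{-2,-1,0,1\}$. The polynomial $t(t-1)(t+2)/2$ equals one at $-1$ and vanishes at the other three points. Hence, with $\Pi_j=E_j(E_j-1)(E_j+2)/2$,
\begin{equation}
\label{proj}
\Pi_jVf=v_{j0}D_jf+\sum_{m\ge1,\,m\ne j}v_{jm}Z_mD_jf+\sum_{m\ge1,\,m\ne j}q_{mj}D_mD_jf.
\end{equation}

First take $i\ge1$ with $i\ne j$. Among the terms in \eqref{proj}, $E_i$ has eigenvalue $1$ on $Z_iD_jf$, eigenvalue $-1$ on $D_iD_jf$, and eigenvalue $0$ on the rest. Applying $E_i(E_i+1)/2$ thus leaves $v_{ji}Z_iD_jf$. Moreover, $D_iZ_iD_jf=(1+E_i)D_jf=D_jf$. So \eqref{identity} holds with
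$$\Psi_{ji}=\tfrac12D_iE_i(E_i+1)\Pi_j.$$
Now take $i=0$, and let $H_j=\sum_{m\ne j}E_m$. This operator has eigenvalues $0$, $1$ and $-1$ on the three groups of terms in \eqref{proj}. So \eqref{identity} holds with
$$\Psi_{j0}=(1-H_j^2)\Pi_j.$$
These operators have degree at most $11$, and $\|\Psi_{ji}\|\lesssim1$ by Lemma~\ref{norm.lem}.

Finally, pairing \eqref{identity} with $p$ gives $w_jv_{ji}=L(\Psi_{ji}V)$. Expanding $\Psi_{ji}$ in monomials and applying the Cauchy--Schwarz inequality yields \eqref{id.bound}.

\section{Proof of Theorem~\ref{main.thm}}

We will use Theorem~\ref{id.thm} in the form
\begin{equation}
\label{diag}
\big\|w_j(V\ell_j-v_{jj}\ell_j)\big\|\lesssim\sqrt{R(V)},\qquad1\le j\le d,\quad V\in\V.
\end{equation}
Put $\xi=\lambda/K=w\delta/K^3$. The constant $C_0$ is taken large enough for the finitely many comparisons below, and $C$ is then chosen in terms of $C_0$.

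\medskip\noindent{\it Sampling error.}
For $M\in\M_{13}$, the polynomial $S_M$ involves at most $13$ variables, and $ES_M^2$ is bounded by an absolute constant. Hence
$$E\sum_{M\in\M_{13}}\big(\hat L(M)-L(M)\big)^2\lesssim1/n.$$
By Markov's inequality and Lemma~\ref{norm.lem}(a), with probability at least $0.99$,
\begin{equation}
\label{good}
\Big|\sqrt{\hat R(V)}-\sqrt{R(V)}\Big|\le\xi\|V\|\quad\text{for all }V\in\V,\qquad\|\hat g-g\|\le\xi.
\end{equation}
We condition on a sample for which this holds. By Theorem~\ref{ann.thm}, we then have $\hat R(E_j)^{1/2}\lesssim\xi$ for every $j$.

\medskip\noindent{\it The random operator.}
Let $G$ be the matrix of the quadratic form $\hat R$, and let $H=(I+G/\lambda^2)^{-1}$, so that $U=H\zeta$. Applying $s/(1+s^2)\le1/2$ to the eigenvalues of $G^{1/2}/\lambda$ gives, for all $V$,
$$\|HV\|\le\|V\|,\qquad\sqrt{\hat R(HV)}\le\frac\lambda2\|V\|,\qquad\|V-HV\|\le\frac{\sqrt{\hat R(V)}}{2\lambda}.$$
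Since $\dim\V\le3d^2$, we have $\|\zeta\|\le20d$ with probability at least $0.99$. In that case, by \eqref{good},
\begin{equation}
\label{U.small}
\|U\|\lesssim1,\qquad\sqrt{R(U)}\lesssim\lambda.
\end{equation}

Write $u_j$ for the coefficient $v_{jj}$ of $U$ in \eqref{coef}. For $i\ne j$, the linear functional $\psi(V)=v_{ii}-v_{jj}$ has norm at most $2\kappa$, and $\psi(E_i)=1$. Because $\|E_i-HE_i\|\lesssim\xi/\lambda=1/K$, we obtain $\psi(HE_i)\ge1/2$. The variable $u_i-u_j=\psi(H\zeta)$ is centered Gaussian. Its standard deviation is the norm of the functional $\psi\circ H$, which is at least $1/(2\|E_i\|)$. A union bound over pairs shows that, with probability at least $0.99$,
\begin{equation}
\label{gap}
\Delta=\min_{i\ne j}|u_i-u_j|\quad\text{satisfies}\quad1/\Delta\lesssim1.
\end{equation}
The rest of the argument is deterministic, given \eqref{good}--\eqref{gap}.

\medskip\noindent{\it Every recorded function is close to a unit.}
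Suppose that $t$ is a grid point, $Q_t(V)\le\gamma^2$, and $h=V\hat g$ has $\|h\|=1$. Then $\|V\|\le\gamma/\lambda$, and so $R(V)^{1/2}\le\gamma+\xi\|V\|\le2\gamma$. Put
$$c_j=w_jv_{jj},\qquad h_0=\sum_{j=1}^dc_j\ell_j.$$
By \eqref{seed}, $Vg=\sum_jw_jV\ell_j$. Hence \eqref{diag} and \eqref{good} give
\begin{equation}
\label{h.close}
\|h-h_0\|\lesssim\xi\|V\|+\sqrt{R(V)}\lesssim\gamma.
\end{equation}
Applying \eqref{diag} to $U$, and using \eqref{U.small},
$$\Big\|Uh_0-\sum_jc_ju_j\ell_j\Big\|\le\sum_j|v_{jj}|\,\big\|w_j(U\ell_j-u_j\ell_j)\big\|\lesssim\|V\|\lambda\le\gamma.$$
We also know that $\|(U-t)h\|\le\gamma$, $\|U\|\lesssim1$ and $|t|\lesssim1$. Combining these bounds,
$$\Big\|\sum_jc_j(u_j-t)\ell_j\Big\|\lesssim\gamma,$$
and so $|c_j(u_j-t)|\lesssim\gamma$ for every $j$, by Lemma~\ref{norm.lem}(c).

Let $j(t)$ be an index for which $u_j$ is nearest to $t$. Every other index has $|u_j-t|\ge\Delta/2$, and therefore $|c_j|\lesssim\gamma$ by \eqref{gap}. Together with \eqref{h.close}, this gives
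$$\|h-c_{j(t)}\ell_{j(t)}\|\lesssim\gamma.$$
Since $\|h\|=1$ and $\|\ell_{j(t)}\|\le2\kappa$, it follows that $|c_{j(t)}|\ge1/(4\kappa)$. In particular $w_{j(t)}\ne0$, so $j(t)\le k$. The gradient of $\ell_{j(t)}$ has length one. Thus, after rescaling, the distance from $h$ to $\mathrm{sign}(c_{j(t)})\ell_{j(t)}$ is $\lesssim\gamma=\delta/K$, and hence is at most $\delta$.

\medskip\noindent{\it Every sensitive unit is recorded.}
Let $|w_j|\ge w$. By Lemma~\ref{norm.lem}(c), $|u_j|\le\kappa\|U\|$, so some grid point $t$ has $|t-u_j|\le\lambda$. Since $\lambda<\Delta/2$, we have $j(t)=j$. Now $E_jg=w_j\ell_j$ and $\|\ell_j\|\ge1$, so
$$\|E_j\hat g-w_j\ell_j\|\lesssim\xi,\qquad\|E_j\hat g\|\ge w/2.$$
By \eqref{diag} and \eqref{U.small},
$$\|(U-t)w_j\ell_j\|\le\big\|w_j(U\ell_j-u_j\ell_j)\big\|+\lambda|w_j|\,\|\ell_j\|\lesssim\lambda.$$
Also $\hat R(E_j)^{1/2}\lesssim\xi$ and $\|E_j\|\lesssim1$. The feasible point $V=E_j/\|E_j\hat g\|$ therefore has $Q_t(V)^{1/2}\lesssim\lambda/w=\gamma/K$, and so $Q_t(V)\le\gamma^2/2$. Hence a function is recorded at $t$, even if the minimum is only attained within a factor of two. By the previous paragraph it is within $\delta$ of $\pm\ell_j$.

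\medskip\noindent{\it Pruning and running time.}
Two recorded functions for the same unit have gradients within $2\delta\le1/(4\kappa)$ of each other, up to sign. For different units, \eqref{regular} gives $|a_i\pm a_j|\ge1/\kappa$, so the gradients are at least $3/(4\kappa)$ apart. Step 3 therefore keeps exactly one function for each recorded unit. All matrices have $d^{O(1)}$ entries, and the number of grid points is $\lesssim1/\lambda$. So the running time is polynomial in $n$.

\section{Proof of Theorems~\ref{input.thm} and~\ref{order.thm}}

The proofs of Theorems~\ref{ann.thm} and~\ref{id.thm}, and formula \eqref{parts}, use only that $p$ is a positive Schwartz function. Gaussianity enters the proof of Theorem~\ref{main.thm} in two places. One is the bound on $ES_M^2$, which is now $B$. The other is the bound on $|w_j|$ in Lemma~\ref{norm.lem}(b), which becomes $|w_j|\le\kappa\sqrt{dB}$. The same proof thus establishes Theorem~\ref{input.thm}, with $d\kappa B$ in place of $d\kappa$ in the definition of $\lesssim$.

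For Theorem~\ref{order.thm}, let $\lesssim$ hide factors $C_s(d\kappa)^{O(s+1)}$. Fix $M\in\M_s$ and put $w_j^M=L(MD_j)$. These numbers are $\lesssim1$, and they vanish for $j>k$. Applying $M$ to \eqref{identity} and pairing with $p$ gives
$$w_j^Mv_{ji}=L(M\Psi_{ji}V).$$
The operator $M\Psi_{ji}$ has degree at most $11+s$, so \eqref{diag} holds for the enlarged risk with $w_j^M$ in place of $w_j$. Likewise, $g_M(x)=\sum_aL(M\partial_a)x_a$ equals $\sum_jw_j^M\ell_j$ up to a constant. These are the only properties of $w_j$ and $g$ that were used. The events \eqref{good}--\eqref{gap} can be arranged for all $M$ at once, by estimating $L$ on $\M_{13+s}$. The deterministic part of the proof then applies to each $M$ in turn.

\section{Proof of Theorem~\ref{inter.thm} and Corollary~\ref{smooth.cor}}

Increase $\kappa$, if necessary, so that $\kappa\ge C_1d/\epsilon$ for a large constant $C_1$. Set
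$$w=\frac{\epsilon^2}{64d\kappa},\qquad\delta=\min\Big\{\frac1{8\kappa},\Big(\frac{\epsilon}{40d}\Big)^2\Big\}.$$
The total sample size $n$ used below is at most $\kappa^{O(1)}$, with an exponent that does not depend on $C_1$. Truncating each $\theta_j$ to $[-\kappa,\kappa]$ changes a label with probability at most $de^{-\kappa^2/2}$. For large $C_1$, this is less than both $\epsilon/8$ and $1/(100n)$. At a cost of $\epsilon/8$ in the error and $0.01$ in the probability, we may therefore assume that the model is $\kappa$-regular.

First estimate $P(S)$ to within $\epsilon/8$, with probability $0.99$. If the estimate is at most $5\epsilon/8$, return the empty set. Otherwise $P(S)\ge\epsilon/2$, and we run ASM.

We claim that the units with $w_j<w$ can all be dropped. Let $I$ be the set of these units, and let $S'\supseteq S$ be the intersection of the remaining halfspaces. Define
$$G(t)=P\big(\ell_j(x)>-t\text{ for }j\in I,\ \ \ell_j(x)>0\text{ for }j\notin I\big).$$
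The function $G$ is smooth, and $G'(0)=\sum_{j\in I}w_j\le dw$. It is a marginal of a log-concave function of $(x,t)$, so it is log-concave by Pr\'ekopa's theorem \citep{prekopa}. Consequently,
$$G(2\kappa)\le G(0)\exp\{2\kappa dw/G(0)\}\le G(0)e^{\epsilon/16}\le P(S)+\epsilon/8.$$
Since $|\theta_j|\le\kappa$, we have $P(\ell_j\le-2\kappa)\le e^{-\kappa^2/2}$. Hence $P(S')\le G(2\kappa)+\epsilon/8\le P(S)+\epsilon/4$, as claimed.

It remains to choose the signs. By Lemma~\ref{sign.lem}, one of $\pm\hat\ell_j$ disagrees in sign with $\ell_j$ with probability at most $\epsilon/(20d)$. This choice is positive on at least nine tenths of the mass of $S$. A majority vote over $O(\log d)$ fresh positive examples therefore finds it for all $j\in J$, with probability $0.99$. Let $\hat S$ be the intersection of the resulting halfspaces. It differs by at most $\epsilon/20$ in probability from $\bigcap_{j\in J}\{\ell_j>0\}$, which lies between $S$ and $S'$. The total error is at most $\epsilon/8+\epsilon/4+\epsilon/20<\epsilon$, and the total failure probability is less than $0.1$.

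For the corollary, condition on all the perturbed normals but the $j$th, and take a unit vector orthogonal to them. The component of the $j$th normal along this vector is Gaussian with variance $\sigma^2/d$. It is therefore smaller than $\sigma/(100d^{3/2})$ in absolute value with probability at most $1/(100d)$. By Markov's inequality, all the perturbed normals have length at most $1+10\sqrt d$ with probability $0.99$. After normalizing them, the hypothesis of Theorem~\ref{inter.thm} holds with $\kappa=O(d^2/\sigma)$.

\section{Proof of Theorem~\ref{max.thm}}

The independence condition implies $k\le d+1$, so $EY^2\le3(d+1)B^2$. Put $\Lambda=B\sqrt{6(d+1)/\pi_0}$, so that $P(|Y|>\Lambda)\le\pi_0/2$. For each observation draw an independent $x_0\sim N(0,1)$, and define
$$y=1\{Y<\Lambda x_0\}=\prod_{j=1}^k1\{\Lambda x_0-\beta_j^Tx-\alpha_j-\eta_j>0\}.$$
This is model \eqref{model} for the covariates $(x_0,x)$, with
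$$\ell_j=\frac{\Lambda x_0-\beta_j^Tx-\alpha_j}{N_j},\qquad N_j=\sqrt{\Lambda^2+|\beta_j|^2}\in[\Lambda,\sqrt2\Lambda].$$
The map $(1,\beta_j)\mapsto(\Lambda,-\beta_j)$ is the restriction of a linear map that does not shrink distances. The new intercepts and the new noise covariance have norm at most one. So the model is $\kappa$-regular with $\kappa=2\Lambda B$.

Let $\Phi$ and $\phi$ be the standard normal distribution function and density. Then $E(y)=E\Phi(-Y/\Lambda)$ and $\theta_j=\alpha_j/N_j$. The $\beta_j$ are distinct, so the maximum in \eqref{max.model} is almost surely attained at a single index. Differentiating under the expectation,
$$w_j=\frac{N_j}{\Lambda}E\big[\phi(Y/\Lambda)\,1\{j\text{ attains the maximum}\}\big]\ge\phi(1)\frac{\pi_0}2\ge\frac{\pi_0}{10}.$$
Hence Theorem~\ref{main.thm}, with $w=\pi_0/10$, returns every $\ell_j$ to within $\delta$, up to sign. The coefficient of $x_0$ in $\ell_j$ is at least $1/\sqrt2$. Rescaling $\hat\ell_j$ so that this coefficient equals $\Lambda$ removes the sign ambiguity and gives $(\alpha_j,\beta_j)$ with error $O(\Lambda\delta)$. It suffices to take $\delta$ to be a small constant multiple of $\epsilon/\kappa$.

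\section{Proof of Corollary~\ref{net.cor}}

Run ASM, and then draw $n_2=O(d\log(2/\epsilon)/\epsilon)$ further examples. Use linear programming to find a halfspace in the features $1\{\hat\ell_j(x)>0\}$ that is consistent with their labels.

Complementing some of the true features $1\{\ell_j(x)>0\}$ leaves $y$ a linear threshold function of them. By Lemma~\ref{sign.lem}, the estimated features agree with the suitably complemented true ones on all $n_2$ examples, except with probability $2dn_2\sqrt\delta$. In that case the program is feasible. Halfspaces in $\mathbb R^k$ have VC dimension $k+1$. So, with probability $0.99$, every consistent halfspace has error at most $\epsilon/2$ on the true features \citep{behw}. Passing to the estimated features adds at most $2d\sqrt\delta$ to the error. Take $\delta=\min\{1/(8\kappa),(\epsilon/(200dn_2))^2\}$.

\section{Supplementary Results}
\label{supp.sec}

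\begin{lemma}
\label{norm.lem}
Suppose that \eqref{model} is $\kappa$-regular.
\begin{enumerate}
\item[(a)] For operators $A$ and $A'$ of bounded degree, $\|AA'\|\lesssim\|A\|\|A'\|$. For $V\in\V$ and affine $h$, $\|Vh\|\lesssim\|V\|\|h\|$.
\item[(b)] We have $1\le\|\ell_j\|\le2\kappa$, and each of $\|D_j\|$, $\|Z_j\|$, $\|E_j\|$ and $|w_j|$ is $\lesssim1$.
\item[(c)] If $h=\sum_{i=0}^dc_i\ell_i$, then $|c_i|\lesssim\|h\|$ for all $i$. For $V\in\V$, $|v_{jj}|\le\kappa\|V\|$.
\end{enumerate}
\end{lemma}

\noindent\textbf{Proof of Lemma~\ref{norm.lem}}.
By the Leibniz rule, a product of two monomials of bounded degree is a sum of boundedly many monomials with bounded coefficients. There are $d^{O(1)}$ such monomials, which gives the first bound in (a). The second is proved in the same way.

For $j\le k$, the length of $b_j$ is the reciprocal of the distance in \eqref{regular}. For $j>k$, $b_j=a_j$. Thus $|b_j|\le\kappa$, and the operator bounds in (b) follow from \eqref{ops} and (a). Also $|w_j|=|E(y\,b_j^Tx)|\le\kappa$.

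For (c), note that $c_i=b_i^T\nabla h$ when $i\ge1$. The coefficient $c_0$ is the value of $h$ at $\sum_j\theta_jb_j$, where $\ell_1,\ldots,\ell_d$ all vanish. Finally, let $N_{ab}$ be the coefficient of $x_b\partial_a$ in $V$. Then $v_{jj}=b_j^T\nabla(V\ell_j)=a_j^TNb_j$, which is at most $\kappa\|V\|$ in absolute value.

\bigskip

\begin{lemma}
\label{sign.lem}
Let $x\sim N(0,I_d)$, and let $\ell$ and $\hat\ell$ be affine, with $|\nabla\ell|=1$ and $\|\hat\ell-\ell\|\le\delta\le1$. Then $\ell(x)$ and $\hat\ell(x)$ differ in sign with probability at most $2\sqrt\delta$.
\end{lemma}

\noindent\textbf{Proof of Lemma~\ref{sign.lem}}.
A disagreement requires $|\ell(x)|\le\sqrt\delta$ or $|\hat\ell(x)-\ell(x)|\ge\sqrt\delta$. The first event has probability at most $\sqrt\delta$, because the density of $\ell(x)$ is less than $1/2$. The second has probability at most $\delta$, because $E(\hat\ell-\ell)^2=\|\hat\ell-\ell\|^2\le\delta^2$.

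\end{document}
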